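\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dist}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}

\title[Law of large numbers for critical interactions]{A Law of Large Numbers with optimal rate for critically singular interacting diffusions}
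\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take $n$ Brownian particles in $\R^d$ that interact in mean field through a measurable kernel bounded by $K+\kappa/|x-y|$. We prove that their empirical measure converges to the solution of the McKean--Vlasov equation in $C([0,T],H^{-m})$, for every $m>d/2$ and every $T$ smaller than the blow-up time. The kernel is not truncated, and it need not be small, continuous, a gradient or divergence free. The initial empirical measure only has to converge weakly to a probability measure without large atoms. The error produced by the dynamics has the optimal order $n^{-1/2}$. The result covers the viscous vortex model and the planar Keller--Segel model, including supercritical masses.

The proof combines the mild formulation with a regularity estimate for the finite system and with a comparison, in relative entropy, to independent particles.
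\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The law of large numbers for mean-field diffusions says that the empirical measure of a large system follows a deterministic nonlinear equation. For Lipschitz interactions it is classical \cite{sznitman}. Several models from fluid mechanics and chemotaxis involve instead a force of size $1/|x-y|$. This singularity is critical: under Brownian scaling it is as strong as the noise at every scale.

Results at this singularity usually rely on the algebraic form of the force and on well-prepared initial data, for instance a bound on an entropy or on a modulated energy. Bechtold and Coppini \cite{BC} pursued the opposite aim of asking nothing of the initial positions except the convergence of their empirical measure. They achieved it through a mild formulation, for very smooth kernels, in a weak-$*$ topology and without a rate.

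We show that this generality in the initial positions is compatible with a critical kernel of arbitrary form and strength, with a strong topology and with the optimal rate. The mechanism is that a critical interaction is small wherever the mass is not concentrated. We prove a version of this principle for the finite system. It follows that the particles stay close to the limit equation as long as its solution does not concentrate.

\subsection{Organization}
This section continues with the model and the notation. Section~\ref{s:main} defines solutions and states Theorem~\ref{thm:main}; a discussion, a comparison with earlier work and an outline of the argument follow. Section~\ref{s:proofs} contains the estimates on the particles and ends with the proof of the theorem. Appendix~\ref{A:pde} treats the limit equation and Appendix~\ref{A:dec} proves a decoupling inequality. Neither appendix uses Section~\ref{s:proofs}.

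\subsection{The model and known results}
Let $d\ge1$, $K>0$ and $\kappa\ge0$, with $\kappa=0$ if $d=1$. Our only assumption on the Borel function $\Gamma:\R^d\times\R^d\to\R^d$ is
\begin{equation}\label{H}
|\Gamma(x,y)|\le K+\frac{\kappa}{|x-y|}\quad(x\ne y),\qquad |\Gamma(x,x)|\le K .
\end{equation}
Given independent $(\cF_t)$-Brownian motions $B^1,\dots,B^n$ and $\cF_0$-measurable initial positions, the particles and their empirical measure are
\begin{equation}\label{eq:ps}
\mathrm dx^i_t=\frac1n\sum_{j=1}^n\Gamma(x^i_t,x^j_t)\dd t+\mathrm dB^i_t,\qquad \nu^n_t=\frac1n\sum_{i=1}^n\delta_{x^i_t}.
\end{equation}
With $(\Gamma*\mu)(x)=\int\Gamma(x,y)\mu(\mathrm dy)$, the expected limit solves
\begin{equation}\label{eq:mv}
\partial_t\nu_t=\tfrac12\Delta\nu_t-\dv[\nu_t(\Gamma*\nu_t)].
\end{equation}

\subsubsection{Known results}
Our starting point is the following convergence statement.

\begin{theorem}[{\cite[Theorem 2.3]{BC}}]\label{thm:BC}
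Let $m>d/2+3$ and $\Gamma\in H^m_yW^{m,\infty}_x$. If $\nu^n_0\rightharpoonup\nu_0$ in $H^{-m}$ in probability, then $\nu^n$ converges in probability, weak-$*$ in $L^\infty([0,T],H^{-m})$, to the solution of the mild form of \eqref{eq:mv}.
\end{theorem}

We do not use it. Apart from textbook material, we rely on four published results.
\begin{enumerate}
\item[(F1)] For bounded Borel $b$, the equation $\mathrm dx_t=b_t(x_t)\dd t+\mathrm dB_t$ has a unique strong solution \cite{Ver}.
\item[(F2)] Its transition density over a time $1/2$ is at most $c\,e^{-|x-y|^2/c}$, where $c$ depends only on $d$ and on a bound for $b$ \cite{Aro}.
\item[(F3)] For a bounded Borel kernel, possibly time dependent, the equation $\mathrm dx_t=(\Gamma_t*\mathrm{Law}(x_t))(x_t)\dd t+\mathrm dB_t$ has a unique weak solution for every initial law \cite{Lac}.
\item[(F4)] A weakly continuous probability solution of $\partial_t\rho=\frac12\Delta\rho-\dv(b\rho)$ with $\int_0^T\la\rho_t,|b_t|\ra\dd t<\infty$ is the flow of marginals of a weak solution of $\mathrm dx_t=b_t(x_t)\dd t+\mathrm dB_t$ \cite{Tre}.
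\end{enumerate}

\subsection{Set-up and notations}
We write $S_t=e^{t\Delta/2}$ and $\norm f_{-m}^2=\int|\hat f(\xi)|^2(1+|\xi|^2)^{-m}\dd\xi$. The norm $\norm\cdot_\infty$ is a true supremum. Throughout, $m>d/2$ is a fixed real number and
\[
\theta=\tfrac16\min\{1,m-\tfrac d2\},\qquad m_0=m-3\theta>\tfrac d2,\qquad q=\frac2{1+2\theta}\in[\tfrac32,2).
\]
Weak convergence in $\cP(\R^d)$ is metrized by $\dist(\mu,\mu')=\inf\E[|X-X'|\wedge1]$, the infimum being over couplings. We have $\norm J_{-m_0}\le c\norm J_\TV$ for every finite measure $J$, and $\norm{\mu-\mu'}_{-m}\le c\,\dist(\mu,\mu')^\theta$. The norm of $\nabla S_t:H^{-m_0}\to H^{-m}$ is at most $c\,t^{-(1-3\theta)/2}$, so H\"older's inequality gives
\begin{equation}\label{eq:duh}
\sup_{t\le T}\Big\lVert\int_0^t\dv S_{t-s}J_s\dd s\Big\rVert_{-m}\le C\Big(\int_0^T\norm{J_s}^q_{-m_0}\dd s\Big)^{1/q}.
\end{equation}

To measure concentration at scale $\ell\ge0$, set
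\[
k_\ell(z)=K+\frac\kappa{|z|\vee\ell},\qquad U_\ell(\mu)=\norm{k_\ell*\mu}_\infty,\qquad N_\ell(\mu)=\ell\,U_\ell(\mu)\quad(\ell>0).
\]
Then $U_\ell$ is nonincreasing and $N_\ell$ is nondecreasing in $\ell$. Moreover $\kappa\mu(\bar B(x,\ell))\le N_\ell(\mu)$, and $N_\ell(\mu)\downarrow\kappa\max_x\mu(\{x\})$ as $\ell\downarrow0$. Since $1\wedge(\ell/|z|)$ is a uniform limit of test functions,
\begin{equation}\label{eq:uc}
N_\ell\text{ is uniformly continuous on }(\cP(\R^d),\norm\cdot_{-m}).
\end{equation}
The truncated kernel $\Gamma^\ell$ equals $\Gamma(x,y)k_\ell(x-y)/k_0(x-y)$ off the diagonal and $\Gamma$ on it. It satisfies \eqref{H}, $|\Gamma^\ell|\le k_\ell$ and $|\Gamma-\Gamma^\ell|\le k_0-k_\ell$.

Two small numbers appear. The first, $\delta\le\min\{1/4,2-q\}$, depends only on $\theta$ and is fixed in Lemma~\ref{lem:flux}; we put $p=2-\delta$. The second, $\eps\in(0,1)$, is chosen afterwards, small in terms of $d,m,\delta$. Given a scale $r\in(0,1]$, we set
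\[
\eps_*=\frac{\eps^2}4,\qquad a_t=\frac\eps{\sqrt{t\wedge r^2}} .
\]
Thus $\eps_*$ depends only on $d$ and $m$. Constants $c$ depend only on $d,m,\delta$, and never on $\eps$. Constants $C$ may also depend on $\eps,K,\kappa,r,T$.

\section{Main result}\label{s:main}

We first specify the solutions of the limit equation.

\begin{definition}[Weak-mild solutions]
A flow $\nu\in C([0,T],\cP(\R^d))$ is a weak-mild solution of \eqref{eq:mv} if $\sup_{0<t\le T}\sqrt t\,U_0(\nu_t)<\infty$ and, for all $h\in C_c^\infty$ and $t\le T$,
\[
\la\nu_t,h\ra=\la\nu_0,S_th\ra+\int_0^t\la\nu_s,(\Gamma*\nu_s)\cdot\nabla S_{t-s}h\ra\dd s .
\]
\end{definition}

The first condition is void if $\kappa=0$. The next statement is proved in Appendix~\ref{A:pde}.

\begin{proposition}[Existence and uniqueness]\label{prop:wp}
Let $\nu_0\in\cP(\R^d)$ satisfy
\begin{equation}\label{eq:atom}
\kappa\max_x\nu_0(\{x\})<\eps_* .
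\end{equation}
Then \eqref{eq:mv} has a unique maximal weak-mild solution, defined on an interval $[0,T^*)$ with $T^*\in(0,\infty]$. For each $T<T^*$ and all small enough $r$,
\begin{equation}\label{eq:nc}
\sup_{t\le T}N_r(\nu_t)\le\eps_* .
\end{equation}
If $T^*<\infty$, then $\liminf_{t\uparrow T^*}N_r(\nu_t)\ge\eps_*$ for every $r\in(0,1]$.
\end{proposition}

Under a strong attraction a positive fraction of the particles may collapse, after which \eqref{eq:ps} can lose its meaning. We therefore require the equation only until the particles concentrate.

\begin{definition}[$r$-solutions]
A continuous adapted process $(x^1,\dots,x^n)$ on $[0,T]$, defined on any filtered space carrying the Brownian motions, is an $r$-solution if \eqref{eq:ps} holds, with absolutely integrable drifts, on $[0,\tau_r\wedge T]$. Here
\[
\tau_r=\inf\{t:N_r(\nu^n_t)\ge3\eps_*\}.
\]
\end{definition}

Every weak solution of \eqref{eq:ps} is an $r$-solution for every $r$.

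\begin{theorem}\label{thm:main}
Let $m>d/2$, and assume \eqref{H} and \eqref{eq:atom}. Let $T<T^*$ and let $r\in(0,1]$ satisfy \eqref{eq:nc}. Then $r$-solutions exist for every $n$ and every law of the initial positions. There is $C=C(d,m,K,\kappa,r,T)$ such that all of them satisfy the following.
\begin{enumerate}
\item[(i)] For arbitrary initial positions,
\begin{equation}\label{eq:main}
\E\Big[\sup_{t\le T}\norm{\nu^n_t-\nu_t}_{-m}\Big]+\bP(\tau_r<T)\le C\Big(\frac1{\sqrt n}+\E\big[\dist(\nu^n_0,\nu_0)^\theta\big]\Big).
\end{equation}
In particular, if $\nu^n_0\to\nu_0$ weakly in probability, then $\nu^n\to\nu$ in $L^1(\Omega;C([0,T],H^{-m}))$.
\item[(ii)] If the initial positions are independent and $\E\nu^n_0=\nu_0$, the left side of \eqref{eq:main} is at most $C/\sqrt n$.
\end{enumerate}
\end{theorem}

\subsection{Discussion}
For $\kappa=0$, condition \eqref{eq:atom} is empty and $T^*=\infty$. When $\nu_0$ is a probability measure, this case already contains Theorem~\ref{thm:BC}. It replaces smooth kernels by bounded measurable ones, $m>d/2+3$ by $m>d/2$, and weak-$*$ convergence by norm convergence with a rate. We do not consider limits $\nu_0$ that have lost mass at infinity.

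Part (ii) includes IID samples from $\nu_0$. It also includes deterministic configurations, compared with the solution started from $\nu^n_0$. If $\kappa<\eps_*$, then $N_r\le Kr+\kappa\le\eps_*$ for small $r$. The bound $C/\sqrt n$ is then uniform over all configurations, even those in which all particles coincide. For large $\kappa$, condition \eqref{eq:atom} still holds for every $\nu_0$ without atoms.

By Lemma~\ref{lem:gauss}, $\nu_t$ has a bounded density for $0<t<T^*$. Since $N_r(\nu_t)\le r(K+c\kappa\norm{\nu_t}_{L^\infty}^{1/d})$, the time $T^*$ is the usual blow-up time of $\norm{\nu_t}_{L^\infty}$. There are two standard examples in the plane.
\begin{itemize}
\item For the vortex kernel $\kappa(x-y)^\perp/|x-y|^2$, the maximum principle gives $T^*=\infty$ for every $\kappa$.
\item For the Keller--Segel kernel $-\kappa(x-y)/|x-y|^2$, one has $T^*=\infty$ exactly when $\kappa\le2$ \cite{Wei}. The theorem gives the rate $n^{-1/2}$ on every finite horizon in the subcritical and critical cases, and on every $[0,T]\subset[0,T^*)$ in the supercritical case.
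\end{itemize}

The rate cannot be improved, by the central limit theorem for $\Gamma=0$. Neither can the range of $m$, since $\delta_0\notin H^{-d/2}$. Some condition on atoms is needed. For Keller--Segel with $\kappa>2$ there is no solution from $\delta_0$, because its second moment would be $(2-\kappa)t$. We do not determine the best $\eps_*$, and $C$ is not uniform in $T$.

\subsection{Comparison with the existing literature}
The method of \cite{BC} has been carried over to kinetic systems in \cite{BeC}. For general singular kernels, most results concern the subcritical class $L^k$, $k>d$, and its time-dependent or Kato-type variants. Convergence without a rate is proved in \cite{HHMT,Tom}, and in \cite{HRZ} for exchangeable chaotic data. Hao, Zhang and Zhao \cite{HZZ} obtain an entropy bound of order $1/n$ per particle for exchangeable data of bounded relative entropy. Cazacu, Richard and Toma\v sevi\'c \cite{CRT} allow non-exchangeable data with moments. For small confined interactions they obtain estimates that are uniform in time, with slower rates in stronger distances. These classes allow singularities off the diagonal, which \eqref{H} does not, but they exclude $1/|x-y|$.

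At the critical singularity, the vortex model is treated in \cite{FHM} under entropy and moment bounds, and quantitatively in \cite{JW,FW} for regular limits and entropically chaotic data. These proofs use the divergence of the kernel. Modulated energies give rates for Riesz interactions \cite{RS,DGR}, some more singular than ours, and for the attractive logarithmic gas below the critical strength \cite{BJW,CRS}. They need a potential and well-prepared data. The duality method of \cite{BDJ} reaches square-integrable kernels, for chaotic data and regular limits; the planar kernels above are not square integrable.

For Keller--Segel with $\kappa\le2$, convergence along subsequences is obtained in \cite{Tar}, following \cite{FJ}; see \cite{Tar2} for the well-posedness of the finite system. Convergence for equations that blow up was obtained for mollified interactions in \cite{ORT}. Nguyen and Serfaty \cite{NS} reach the blow-up time without mollification for \emph{noiseless} systems. Their kernels may be more singular than ours when $d\ge3$, but are smooth off the diagonal and nearly antisymmetric, and their data are well prepared at all scales above $n^{-1/d}$.

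To our knowledge, Theorem~\ref{thm:main} is the first law of large numbers for the whole class \eqref{H}, even for IID data and without a rate. It also appears to be the first for the supercritical Keller--Segel diffusion without cut-off.

\subsection{Strategy of the proof}
Everything takes place before $\tau_r$. We first bound the time that pairs of particles spend close together (Lemma~\ref{lem:pair}). This is a localized version of the computation of Fournier and Jourdain \cite{FJ} on small powers of $|x^i-x^j|$. Inserted in the mild formulation, it shows that the potential of $\nu^n_t$, truncated at distance about $\sqrt t/n$, is at most $a_t$ (Lemma~\ref{lem:pot}). This is a particle analogue of the theory of measure data with small atoms \cite{GMO}.

We then restart at a polynomially small time and compare the system with independent particles having different laws, as is done for non-exchangeable systems in \cite{JPS}. We use the entropy argument of Jabin and Wang \cite{JW} in its Girsanov form; see \cite{Lac,HZZ}. Two obstacles arise. The drift need not be square integrable, so we impose a speed limit on it (Lemma~\ref{lem:speed}). The kernel has no exponential moments, so we replace the usual large deviation estimate by a self-normalized one (Lemma~\ref{lem:dec}), based on classical symmetrization and decoupling \cite{dlPG}.

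The resulting entropy bound is a small power of $n$, which alone would lose the optimal rate. Following an idea of Wang, Zhao and Zhu \cite{WZZ}, we use it only for the quadratic term in the equation for the error. The linear term is handled by duality (Lemma~\ref{lem:lin}). Finally, particles that stay close to $\nu$ cannot concentrate, which removes the stopping time.

\section{Proofs}\label{s:proofs}

We continue an $r$-solution after $\tau_r$ by free Brownian motion. This is harmless, since we will bound $\bP(\tau_r<T)$ and $\cP(\R^d)$ is bounded in $H^{-m}$. With $v_{ij}=|x^i-x^j|$, we then have $\mathrm dx^i_t=b^i_t\dd t+\mathrm dB^i_t$ on $[0,T]$, where
\begin{equation}\label{eq:ito}
\int_0^T|b^i_t|\dd t<\infty,\qquad |b^i_t|\le\one_{\{N_r(\nu^n_t)\le\eps^2\}}\Big(K+\frac\kappa n\sum_{j\ne i}\frac1{v_{ij}}\Big).
\end{equation}
By the occupation formula for one coordinate of $x^i-x^j$, almost surely $v_{ij}>0$ for almost every time.

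\subsection{The mild formulation and its noise term}
Let $J^n_t=\frac1n\sum_ib^i_t\delta_{x^i_t}$ be the flux of the particles. The next lemma includes the norm bound on the noise asked for in \cite[\S3.2]{BC}.

\begin{lemma}\label{lem:mild}
For $h\in C_b^\infty$ and $s\le t\le T$,
\begin{equation}\label{eq:mild}
\la\nu^n_t,h\ra=\la\nu^n_s,S_{t-s}h\ra+\int_s^t\la J^n_u,\nabla S_{t-u}h\ra\dd u+w_{s,t}(h),
\end{equation}
where $w_{s,t}(h)=\frac1n\sum_i\int_s^t\nabla S_{t-u}h(x^i_u)\cdot\mathrm dB^i_u$. Moreover,
\[
\E\Big[\sup_{s\le t\le T}\norm{w_{s,t}}_{-m}^2\,\Big|\,\cF_s\Big]\le\frac Cn .
\]
\end{lemma}

\begin{proof}
The identity is It\^o's formula, and it defines $w_{s,t}$ pathwise as an element of $H^{-m}$. For $h(x)=e^{\mathrm i\xi\cdot x}$ we have $w_{s,t}(h)=\int_s^te^{-|\xi|^2(t-u)/2}\dd M_u$, where the real and imaginary parts of $M$ have brackets of density at most $|\xi|^2/n$. Hence $w_{s,t'}(h)-w_{s,t}(h)$ is a stochastic integral with bracket at most
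\[
\frac cn\min\{1,|\xi|^2|t'-t|\}\le\frac cn|\xi|^{2\theta}|t'-t|^\theta .
\]
The Burkholder--Davis--Gundy inequality and Kolmogorov's criterion give $\E[\sup_t|w_{s,t}(h)|^2\,|\,\cF_s]\le C|\xi|^{2\theta}/n$. Integrate against $(1+|\xi|^2)^{-m}$.
\end{proof}

\subsection{Controlling close encounters}

\begin{lemma}\label{lem:pair}
Assume \eqref{eq:ito}. Let $0<\ell\le r$ and $s<t\le T$. Let $W\equiv1$, or $W_u(y)=(|y-x|^2+t-u+\ell^2)^{-1}$ for a fixed $x\in\R^d$. For each $\zeta>0$, with probability at least $1-e^{-\zeta}$,
\begin{multline*}
\int_s^t\frac\kappa{n^2}\sum_{i\ne j}W_u(x^i_u)\frac{\ell^{p-1}}{v_{ij}^p}\one_{\{v_{ij}\le\ell\}}\dd u\\
\le c\Big[\ell^2U_\ell(\nu^n_s)\la\nu^n_s,W_s\ra+\int_s^tU_\ell(\nu^n_u)\la\nu^n_u,W_u\ra\dd u+\frac{\kappa\ell\zeta\norm W_\infty}n\Big].
\end{multline*}
\end{lemma}

\begin{proof}
We may assume $\kappa>0$, so that $d\ge2$. Both weights satisfy $\ell|\nabla W|+\ell^2(|\Delta W|+|\partial_uW|)\le cW$. In particular, writing $W_i=W_u(x^i_u)$, we have $W_j\le cW_i$ when $v_{ij}\le2\ell$.

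Fix a smooth nonincreasing $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\alpha\in(0,\ell)$ set
\[
\psi(v)=\chi(v/\ell)\Big(\frac\ell{v+\alpha}\Big)^{1-\delta},\qquad\bar\psi=\psi+\one_{[0,2\ell]},\qquad\phi(z)=-\int_{|z|}^\infty\psi(v)\dd v .
\]
For $v=|z|>0$ we have $-c\ell\one_{\{v\le2\ell\}}\le\phi\le0$, $|\nabla\phi|=\psi(v)$ and
\[
\Delta\phi=\psi'(v)+\frac{d-1}v\psi(v)\ge\delta\frac{\psi(v)}v-\frac c\ell\one_{\{v\le2\ell\}}.
\]
Define
\[
V=\frac1{n^2}\sum_{i\ne j}W_i\phi(x^i-x^j),\quad D=\frac1{n^2}\sum_{i\ne j}W_i\frac{\psi(v_{ij})}{v_{ij}},\quad F=\frac1{\ell n^2}\sum_{i\ne j}W_i\one_{\{v_{ij}\le2\ell\}}.
\]
Apply It\^o's formula to $V$, first with $|z|$ replaced by $(|z|^2+\sigma^2)^{1/2}$ in $\phi$. As $\sigma\to0$, the gradients stay bounded and the Laplacians stay bounded below. By Fatou's lemma, $\int_s^tD\dd u<\infty$ and It\^o's formula for $V$ holds as a lower bound. The cross term satisfies
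\[
|\nabla W\cdot\nabla\phi|\le cW\frac{\psi(v)}\ell\le W\Big(\frac\delta2\frac{\psi(v)}v+\frac c\ell\one_{\{v\le2\ell\}}\Big),
\]
as one sees by separating the small values of $v/\ell$. Therefore
\begin{equation}\label{eq:V}
V_t-V_s\ge\int_s^t\Big(\frac\delta2D-cF-\sum_i|\nabla_iV||b^i|\Big)\dd u+M_t,
\end{equation}
where $M$ is a martingale with bracket $\int_s^\cdot\sum_i|\nabla_iV|^2\dd u$, and $|\nabla_iV|\le cn^{-2}W_i\sum_{j\ne i}\bar\psi(v_{ij})$.

When the drift is not zero we have $N_\ell(\nu^n_u)\le\eps^2$. Hence
\[
|b^i|\le\frac{\eps^2}\ell+\frac\kappa n\sum_{l\ne i}\frac{\one_{\{v_{il}\le\ell\}}}{v_{il}},\qquad\frac\kappa n\#\{l:v_{il}\le2\ell\}\le2\eps^2 .
\]
The function $\bar\psi$ is nonincreasing and $\bar\psi\le3\psi$ on $[0,\ell]$. Distinguishing $v\le v'$ from $v>v'$ gives
\[
\bar\psi(v)\frac{\one_{\{v'\le\ell\}}}{v'}\le3\frac{\psi(v)}v\one_{\{v'\le2\ell\}}+3\frac{\psi(v')}{v'}\one_{\{v\le2\ell\}}.
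\]
Together with $\psi(v)/\ell\le2\psi(v)/v$, these bounds yield $\sum_i|\nabla_iV||b^i|\le c\eps^2(D+F)$.

Next, $\psi(v)\le2\ell/v$, so the Cauchy--Schwarz inequality gives $\sum_i|\nabla_iV|^2\le c_1\ell\norm W_\infty n^{-1}(D+F)$. With probability at least $1-e^{-\zeta}$ we have $-M_t\le\frac\gamma2\la M\ra_t+\zeta/\gamma$, where we choose $\gamma=\delta n/(4c_1\ell\norm W_\infty)$. Since $V_t\le0$ and $|V_s|\le c\ell^2F_s$, for small $\eps$ inequality \eqref{eq:V} becomes
\[
\frac\delta4\int_s^tD\dd u\le c\ell^2F_s+c\int_s^tF\dd u+\frac{c\ell\zeta\norm W_\infty}n .
\]
The right side does not depend on $\alpha$, and $D$ increases as $\alpha\downarrow0$. The bound thus passes to the limit with the same probability. We conclude with $\kappa F_u\le2U_\ell(\nu^n_u)\la\nu^n_u,W_u\ra$.
\end{proof}

Let $G_t=\frac\kappa{n^2}\sum_{i\ne j}v_{ij}^{-p}$. The case $W\equiv1$, $\ell=r$ and Jensen's inequality give a constant $C_0>0$ such that
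\begin{equation}\label{eq:G}
\bP\Big(\int_0^TG_t\dd t\ge C_0\big(1+\tfrac\zeta n\big)\Big)\le e^{-\zeta},\qquad\frac1n\sum_i|b^i_t|^p\le C(1+G_t).
\end{equation}

\subsection{Controlling the potential}
Until Proposition~\ref{prop:det} has been proved, the initial positions are deterministic. We may assume that $n$ exceeds any given constant $C$. Set
\[
\lambda=n^{\delta-1},\qquad t_0=n^{-3/\theta},\qquad\ell_t=\lambda\sqrt{t\vee t_0},
\]
and note that
\begin{equation}\label{eq:scales}
n\ell_ta_t\ge\eps n^\delta\quad(t>0),\qquad\ell_ta_t\le C\lambda\quad(t_0\le t\le T).
\end{equation}

\begin{lemma}\label{lem:pot}
With probability at least $1-C/n$, we have $U_{\ell_t}(\nu^n_t)<a_t$ for all $t\in(0,\tau_r\wedge T]$.
\end{lemma}

\begin{proof}
We may assume $\tau_r>0$. Then $K\le\eps^2/r\le\eps a_t$, which settles the case $\kappa=0$. For $t\le\ell_0^2\wedge\tau_r$ we have $U_{\ell_0}(\nu^n_t)\le\eps^2/\ell_0\le\eps a_t$.

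\emph{Step 1: a fixed point of space-time.} Fix $x\in\R^d$ and $t\in[\ell_0^2,T]$. Let $\mathcal G_t$ be the event that $t\le\tau_r$ and $U_{\ell_u}(\nu^n_u)\le a_u$ for all $u\le t$. We claim that
\begin{equation}\label{eq:point}
\bP\big(\mathcal G_t\cap\{k_{\ell_t}*\nu^n_t(x)>c\eps a_t\}\big)\le2e^{-n^{\delta/2}}.
\end{equation}
Write $\ell=\ell_t$, $\sigma=(t\wedge r^2)/2$ and $s=t-\sigma$, so that $\ell^2\le2\sigma$. On $\mathcal G_t$ we have $U_\ell(\nu^n_u)\le2a_t$ for $u\in[s,t]$.

The function $\Theta=S_1|\cdot|^{-1}$ is comparable to $(1+|y|)^{-1}$ and satisfies $|\nabla\Theta(y)|\le c(1+|y|^2)^{-1}$. Let $h=S_{\ell^2}|\cdot-x|^{-1}$ and let $W$ be the second weight of Lemma~\ref{lem:pair}. By scaling,
\[
k_\ell(\cdot-x)\le K+c\kappa h,\qquad\kappa S_\sigma h\le c\,k_{\sqrt\sigma}(\cdot-x),\qquad|\nabla S_{t-u}h|\le cW_u .
\]
Also, on $\mathcal G_t$,
\begin{equation}\label{eq:W}
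\kappa\la\nu^n_u,W_u\ra\le2a_t(t-u+\ell^2)^{-1/2}.
\end{equation}
We bound on $\mathcal G_t$ the three terms of \eqref{eq:mild} for the test function $\kappa h$. The first is at most $cU_{\sqrt\sigma}(\nu^n_s)\le c\eps^2/\sqrt\sigma\le c\eps a_t$.

For the second, use $|b^i|\le U_\ell(\nu^n_u)+\frac\kappa n\sum_{j\ne i}\ell^{p-1}v_{ij}^{-p}\one_{\{v_{ij}\le\ell\}}$, Lemma~\ref{lem:pair} with $\zeta=n^{\delta/2}$, and \eqref{eq:W}. Outside an event of probability $e^{-\zeta}$, this term is at most
\[
c\Big(\frac{\ell^2}{\sqrt\sigma}a_t^2+\sqrt\sigma\,a_t^2+\frac{\kappa^2\zeta}{n\ell}\Big)\le c\eps a_t ,
\]
by \eqref{eq:scales} and because $\sqrt\sigma a_t\le\eps$.

The third is a stochastic integral. By \eqref{eq:W} and \eqref{eq:scales}, its bracket on $\mathcal G_t$ is at most
\[
\frac{c\kappa a_t}n\int_s^t(t-u+\ell^2)^{-3/2}\dd u\le\frac{c\kappa a_t}{n\ell}\le Cn^{-\delta}a_t^2 .
\]
So the probability that $\mathcal G_t$ holds and this term exceeds $\eps a_t$ is at most $e^{-n^\delta/C}$. This proves \eqref{eq:point}.

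\emph{Step 2: all points.} By \eqref{eq:G}, $p\ge3/2$ and the Gaussian tails of Brownian H\"older norms, with probability at least $1-C/n$ we have $|x^i_t-x^i_s|\le Cn|t-s|^{1/3}$ for all $i,s,t$. Take a time grid starting at $\ell_0^2$ with mesh $(\ell_0/n^2)^3$. In one step each particle moves by at most $\ell_0$. Take also an $\ell_0$-net of the $n^2$-neighbourhood of the initial positions. The grid and the net have polynomially many points, so we may discard all the corresponding events in \eqref{eq:point}.

Suppose that the conclusion first fails at a time $t'\le\tau_r\wedge T$. Then $t'>\ell_0^2$. Let $t\le t'$ be the last grid time; then $\mathcal G_t$ holds and $a_t\le2a_{t'}$. Since $k_\ell(z)\le3k_\ell(z')$ for $|z-z'|\le2\ell$, we get $k_{\ell_{t'}}*\nu^n_{t'}\le c\eps a_{t'}$ on the neighbourhood. A point outside it is at distance at least $r$ from all particles, so there $k_{\ell_{t'}}*\nu^n_{t'}\le U_r(\nu^n_{t'})\le\eps a_{t'}$. For small $\eps$ this is a contradiction.
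\end{proof}

Define
\[
\tau=T\wedge\tau_r\wedge\inf\Big\{t>0:\ U_{\ell_t}(\nu^n_t)\ge a_t\ \text{ or }\int_0^tG_s\dd s\ge2C_0\Big\}.
\]
By \eqref{eq:G} and Lemma~\ref{lem:pot},
\begin{equation}\label{eq:tau}
\bP(\tau<\tau_r\wedge T)\le C/n .
\end{equation}

\subsection{Controlling the nonlinear terms}

\subsubsection{A speed limit}
The next lemma replaces a drift by a bounded one, while changing the trajectory only on a small set of times.

\begin{lemma}\label{lem:speed}
Let $\beta$ be a progressively measurable process in $\R^{nd}$ with $\int_s^T|\beta|^p\dd t<\infty$, and let $\Lambda>0$. There is a progressively measurable $\tilde\beta$ with $|\tilde\beta|\le2\Lambda$ such that
\[
\int_s^T|\tilde\beta|^2\le4\Lambda^\delta\int_s^T|\beta|^p,\qquad\mathrm{Leb}\Big\{t:\int_s^t\tilde\beta\ne\int_s^t\beta\Big\}\le\frac1\Lambda\int_s^T|\beta| .
\]
\end{lemma}

\begin{proof}
Let $\beta'=\beta\one_{\{|\beta|>\Lambda\}}$ and $L_t=\int_s^t|\beta'|$. Write $\int_s^t\beta'=\gamma(L_t)$, where $\gamma$ is the $1$-Lipschitz parametrization by arc length. Put
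\[
\tilde L_t=\min_{s\le u\le t}\{L_u+\Lambda(t-u)\}.
\]
This function is nondecreasing and $\Lambda$-Lipschitz, and $\tilde L\le L$. It has slope $\Lambda$ on the open set $\{\tilde L<L\}$, whose measure is therefore at most $L_T/\Lambda$. The process $\gamma(\tilde L_t)$ is adapted because $\tilde L\le L$. Take $\tilde\beta=\beta-\beta'+\frac{\mathrm d}{\mathrm dt}\gamma(\tilde L_t)$. The square of the last term has integral at most $\Lambda L_T\le\Lambda^\delta\int|\beta|^p$, and $|\beta-\beta'|^2\le\Lambda^\delta|\beta|^p$.
\end{proof}

Apply this to the whole drift $b$ and let $\Lambda\to\infty$. By Girsanov's theorem, Brownian motion with a bounded drift has absolutely continuous marginals. It follows that
\begin{equation}\label{eq:ac}
\text{given $\cF_s$, the law of $(x^1_t,\dots,x^n_t)$ has a density for almost every $t>s$.}
\end{equation}

\subsubsection{Comparison with independent particles}
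We may work on the canonical space of $(x,B)$. On the event $\{\tau>t_0\}$, let $\bP_0$ and $\E_0$ denote the conditional law and expectation given $\cF_{t_0}$. Put $\Gamma_t=\Gamma^{\ell_t}$. By (F3), equation \eqref{eq:mv} with kernel $\Gamma_t$ has a solution $(\mu_t)_{t_0\le t\le T}$ with $\mu_{t_0}=\nu^n_{t_0}$. By (F1), $\mu_t=\frac1n\sum_i\mu^i_t$, where $\mu^i_t$ is the law of the solution of
\begin{equation}\label{eq:ref}
\mathrm dy_t=(\Gamma_t*\mu_t)(y_t)\dd t+\mathrm dB^i_t
\end{equation}
started from $x^i_{t_0}$. Set
\[
T'=T\wedge\inf\{t\ge t_0:N_r(\mu_t)\ge\eps^2\},\qquad\tau'=\tau\wedge T',\qquad\eta_t=\nu^n_t-\mu_t .
\]
Under $\bP_0$, both $\mu$ and $T'$ are deterministic. By Lemma~\ref{lem:apriori}, $U_0(\mu_t)\le a_{t-t_0}$ on $(t_0,T']$. For $t\le2t_0$, \eqref{eq:g1} also gives $U_{\ell_t}(\mu_t)\le cU_{\ell_0}(\nu^n_{t_0})\le ca_{t_0}$. Hence
\begin{equation}\label{eq:Umu}
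U_{\ell_t}(\mu_t)\le ca_t,\qquad t_0\le t\le T'.
\end{equation}

Let $\beta^i_t=\one_{\{t<\tau'\}}((\Gamma-\Gamma_t)*\nu^n_t)(x^i_t)$ and $e_t=\frac1n\sum_i|\beta^i_t|$. For $t_0\le t<\tau'$, the difference of the fluxes is
\begin{equation}\label{eq:split}
J^n_t-(\Gamma_t*\mu_t)\mu_t=\cL_t+\cQ_t+\cS_t,
\end{equation}
with linear, quadratic and short-range parts
\[
\cL_t=(\Gamma_t*\mu_t)\eta_t+(\Gamma_t*\eta_t)\mu_t,\qquad\cQ_t=(\Gamma_t*\eta_t)\eta_t,\qquad\cS_t=\frac1n\sum_i\beta^i_t\delta_{x^i_t}.
\]
We write $X\lessapprox Y$ if $X\le Cn^{A\delta}Y$, where $A$ depends only on $\theta$. For instance $\log n$, $t_0^{-\delta}$ and $\ell_0^{-\delta}$ are all $\lessapprox1$. Test functions will take values in the Hilbert space $\cH=H^{-m_0}$.

\begin{lemma}\label{lem:ent}
There is a function $R_t\ge\E_0e_t$ on $[t_0,T']$, deterministic under $\bP_0$, such that
\[
\E_0\big[\one_{\{t<\tau'\}}\norm{\la\cQ_t,f\ra}_\cH\big]\le R_t\norm f_\infty
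\]
for every bounded Borel $f:\R^d\to\cH^d$, and
\[
\int_{t_0}^{T'}\frac{R_t}{\sqrt t}\dd t+\E_0\int_{t_0}^{T'}e_t^p\dd t\lessapprox\frac1n .
\]
\end{lemma}

\begin{proof}
All time integrals are over $[t_0,T']$ unless indicated.

\emph{Step 1: the short-range part.} For $t<\tau'$ we have $\frac\kappa n\#\{j:v_{ij}\le\ell_t\}\le\ell_ta_t\le C\lambda$. H\"older's inequality gives $\sum_i|\beta^i_t|^p\le Cn\lambda^{p-1}G_t\le Cn^{2\delta}G_t$. Also $t^{-1/2}e_t\le t^{-1/2}\ell_t^{p-1}G_t\le\lambda\ell_0^{-\delta}G_t$. By the definition of $\tau$, almost surely
\begin{equation}\label{eq:beta}
\int|\beta_t|^p\dd t\le\int\sum_i|\beta_t^i|^p\dd t\lessapprox1,\qquad\int\big(e_t^p+t^{-1/2}e_t\big)\dd t\lessapprox\frac1n .
\end{equation}

\emph{Step 2: the entropy.} Apply Lemma~\ref{lem:speed} to $\beta=(\beta^i)_i$ with $\Lambda=n^2/t_0$. Let $y_t=x_t+\int_{t_0}^t(\tilde\beta-\beta)$ for $t\le\tau'$. After $\tau'$, let each $y^i$ follow \eqref{eq:ref}. Put
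\[
E_t=\{t<\tau',\ y_t=x_t\},\qquad\pi_t=\bP_0(t<\tau',\ y_t\ne x_t).
\]
By \eqref{eq:beta}, $\int|\tilde\beta|^2\lessapprox1$ and $\int\pi_t\dd t\lessapprox t_0/n^2$. The drift of $y^i$ is $(\Gamma_t*\mu_t)(y^i_t)+z^i_t$, where
\[
z^i_t=\one_{\{t<\tau'\}}\big[(\Gamma_t*\nu^n_t)(x^i_t)-(\Gamma_t*\mu_t)(y^i_t)+\tilde\beta^i_t\big]
\]
is bounded. By Girsanov's theorem and (F1), the relative entropy satisfies
\[
1+\mathrm{Ent}\Big(\mathrm{Law}_{\bP_0}(y_t)\,\Big|\,\bigotimes_i\mu^i_t\Big)\le H_t:=1+\frac12\E_0\int_{t_0}^t|z_s|^2\dd s .
\]
We use Lemma~\ref{lem:dec} with $Y=y_t$, $\ell=\ell_t$, $a=ca_t$ and $E=E_t$. Its hypotheses follow from \eqref{eq:scales}, \eqref{eq:Umu} and the definition of $\tau$. Since $k_{\ell_t}^2\le C\ell_0^{-\delta}k_0^p$, estimate \eqref{eq:g2} for $\mu^i$ shows that the quantity $V=V_t$ of that lemma obeys
\[
V_t\le C\ell_0^{-\delta}\big((t-t_0)^{-p/2}+\E_0[\one_{\{t<\tau'\}}G_t]\big),\qquad\text{so}\qquad\int V_t\dd t\lessapprox1 .
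\]
On $E_t$ we have $z^i_t=(\Gamma_t*\eta_t)(y^i_t)+\tilde\beta^i_t$. In all cases $|z^i_t|\le ca_t+|\tilde\beta^i_t|$. Thus \eqref{eq:dec1} gives
\[
\E_0|z_t|^2\le c\big(a_t^2H_t+V_t+\E_0|\tilde\beta_t|^2+na_t^2\pi_t\big).
\]
As $a_t^2\le1/t_0$, the last three terms have integral $\lessapprox1$. Moreover $\exp(c\int a_t^2\dd t)\le Ct_0^{-c\eps^2}\le Cn^\delta$ for small $\eps$. Gronwall's lemma yields $H_{T'}\lessapprox1$.

\emph{Step 3: the quadratic part.} We use \eqref{eq:dec2} on $E_t$, and $\norm{\cQ_t}_\TV\le ca_t$ on the rest of $\{t<\tau'\}$. So we can take
\[
R_t=\frac cn\sqrt{H_t(a_t^2H_t+V_t)}+ca_t\pi_t+\E_0e_t .
\]
The bound on $\int t^{-1/2}R_t\dd t$ follows from the first two steps, the Cauchy--Schwarz inequality and $\int t^{-1}\dd t\le C\log n$.
\end{proof}

\subsection{Controlling the linear term}
We keep the setting of the previous subsection. For $f:\R^d\to\cH^d$ we have $\la\cL_t,f\ra=\la\eta_t,\cA_tf\ra$, where
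\[
\cA_tf(x)=f(x)\cdot(\Gamma_t*\mu_t)(x)+\int f(y)\cdot\Gamma_t(y,x)\mu_t(\mathrm dy).
\]
By \eqref{eq:Umu}, $\norm{\cA_tf}_\infty\le ca_t\norm f_\infty$. The function $\cA_tf$ is only measurable, so we need to test $\eta_t$ against measurable functions.

\begin{lemma}\label{lem:lin}
For almost every $t\in(t_0,T')$ and every Borel $\Psi:\R^d\to\cH$ with $\norm\Psi_\infty\le1$,
\[
\E_0\big[\one_{\{t<\tau'\}}\norm{\la\eta_t,\Psi\ra}_\cH^q\big]\le C\big(n^{-q/2}+\bar R_t\big),\qquad\bar R_t:=\int_{t_0}^t\frac{(t/s)^\delta R_s}{\sqrt{t-s}}\dd s .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the backward equation.} We solve
\[
u_s=S_{t-s}\Psi+\int_s^tS_{v-s}\cA_v\nabla u_v\dd v,\qquad t_0\le s<t,
\]
as a fixed point problem for $\nabla u$, in the norm $\sup_s(t-s)^{1/2}(s/t)^\delta e^{-\gamma(t-s)}\norm{\nabla u_s}_\infty$. We have $\norm{\nabla S_vg}_\infty\le cv^{-1/2}\norm g_\infty$ and $a_v\le\eps v^{-1/2}+1/r$. Splitting at $(s+t)/2$ gives
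\[
\int_s^t\frac{v^{-1/2-\delta}\dd v}{\sqrt{(v-s)(t-v)}}\le\frac{c\,s^{-\delta}}{\sqrt{t-s}},\qquad\int_s^t\frac{e^{-\gamma(v-s)}\dd v}{\sqrt{(v-s)(t-v)}}\le\frac c{\sqrt{\gamma(t-s)}} .
\]
The map therefore has Lipschitz constant at most $c(\eps+r^{-1}\gamma^{-1/2})$, which is below $1/2$ for small $\eps$ and large $\gamma$. We obtain
\begin{equation}\label{eq:u}
\norm{\nabla u_s}_\infty\le\frac{C(t/s)^\delta}{\sqrt{t-s}},\qquad\int_{t_0}^ta_s\norm{\nabla u_s}_\infty\dd s\le C,\qquad\norm{u_s}_\infty\le C .
\end{equation}

\emph{Step 2: duality.} The function $u^\sigma=S_\sigma u$ is smooth in space, satisfies \eqref{eq:u}, and solves $(\partial_s+\frac12\Delta)u^\sigma=-S_\sigma\cA_s\nabla u_s$. Since $\eta_{t_0}=0$, It\^o's formula and \eqref{eq:split} give, on $\{t<\tau'\}$,
\begin{equation}\label{eq:dual}
\la\eta_t,S_\sigma\Psi\ra=M^\sigma+\int_{t_0}^t\la\cQ_s+\cS_s,\nabla u^\sigma_s\ra\dd s+\int_{t_0}^t\la\eta_s,\cA_s\nabla u^\sigma_s-S_\sigma\cA_s\nabla u_s\ra\dd s,
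\end{equation}
where $M^\sigma=\frac1n\sum_i\int_{t_0}^{t\wedge\tau'}\nabla u^\sigma_s(x^i_s)\cdot\mathrm dB^i_s$. By Lemma~\ref{lem:ent}, the first integral has $L^1(\bP_0)$ norm at most $C\bar R_t$ on this event.

The measure $\mu_s$ has a density for $s>t_0$. Hence the test function in the last integral tends to $0$ almost everywhere as $\sigma\to0$. It is bounded by $ca_s\norm{\nabla u_s}_\infty$, so by \eqref{eq:ac} that integral tends to $0$ in $L^1(\bP_0)$. Likewise, the left side tends to $\la\eta_t,\Psi\ra$ for every $t$ at which \eqref{eq:ac} holds.

To estimate $M^\sigma$, apply It\^o's formula to $\frac1n\sum_i\norm{u^\sigma_s(x^i_s)}_\cH^2$. Since $\frac1n\sum_i|b^i_s|\le a_s+e_s$ before $\tau'$, \eqref{eq:u} gives
\begin{align*}
n\,\E_0\norm{M^\sigma}_\cH^2&=\E_0\int_{t_0}^{t\wedge\tau'}\la\nu^n_s,\norm{\nabla u^\sigma_s}_{\cH^d}^2\ra\dd s\\
&\le C+C\int_{t_0}^t(a_s+R_s)\norm{\nabla u_s}_\infty\dd s\le C(1+\bar R_t).
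\end{align*}
Hence $\E_0\norm{M^\sigma}_\cH^q\le Cn^{-q/2}(1+\bar R_t)$. The left side of \eqref{eq:dual} has norm at most $2$, and $\min\{2,X+Y\}^q\le4X^q+4Y$ for $X,Y\ge0$. Letting $\sigma\to0$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:flux}
If $\delta$ is small enough in terms of $\theta$, then $\E_0\sup_{t_0\le t\le\tau'}\norm{\eta_t}_{-m}\le C/\sqrt n$.
\end{lemma}

\begin{proof}
The map $x\mapsto\delta_x$ is bounded and continuous from $\R^d$ to $\cH$. Placing it in the $l$th coordinate gives a function $f:\R^d\to\cH^d$ such that $\la J,f\ra$ is the $l$th component of any vector measure $J$. Lemma~\ref{lem:lin}, applied to $\Psi=\cA_tf/(Ca_t)$, gives
\[
\E_0\int_{t_0}^{\tau'}\norm{\cL_t}_{-m_0}^q\dd t\le C\int_{t_0}^{T'}a_t^q(n^{-q/2}+\bar R_t)\dd t\le Cn^{-q/2}+C\int_{t_0}^{T'}\frac{\bar R_t}t\dd t .
\]
Here we used $q<2$. The last integral is $\lessapprox1/n$ by Lemma~\ref{lem:ent}, because $(t/s)^\delta\lessapprox1$ and $\int_s^\infty t^{-1}(t-s)^{-1/2}\dd t=\pi s^{-1/2}$.

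Before $\tau'$ we also have $\norm{\cQ_t}^q_{-m_0}\le Ct^{-1/2}\norm{\cQ_t}_{-m_0}$ and $\norm{\cS_t}^q_{-m_0}\le C(e_t+e_t^p)$. Using Lemma~\ref{lem:ent} again, we find $A=A(\theta)$ such that
\[
\E_0\int_{t_0}^{\tau'}\norm{\cL_t+\cQ_t+\cS_t}_{-m_0}^q\dd t\le Cn^{-q/2}+Cn^{A\delta-1}.
\]
We now fix $\delta$ so that $A\delta\le1-q/2$. By \eqref{eq:mild} and \eqref{eq:split},
\[
\eta_t=w_{t_0,t}-\int_{t_0}^t\dv S_{t-s}(\cL_s+\cQ_s+\cS_s)\dd s,\qquad t\le\tau'.
\]
Lemma~\ref{lem:mild} and \eqref{eq:duh} conclude the proof.
\end{proof}

\subsection{Proving Theorem \ref{thm:main}}

\subsubsection{Removing the stopping times}
To obtain both parts of the theorem, we compare the particles with an approximate solution of \eqref{eq:mv}. Admissible flows $\rho$ and their defect $\omega(\rho)$ are introduced in Definition~\ref{def:adm}.

\begin{proposition}\label{prop:det}
Let the initial positions be deterministic, and let $\rho$ be admissible on $[0,T]$ with $\sup_tN_r(\rho_t)\le2\eps_*$. Then
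\[
\E\sup_{t\le T}\norm{\nu^n_t-\rho_t}_{-m}+\bP(\tau_r<T)\le C\mathcal E,\qquad\mathcal E:=n^{-1/2}+\dist(\nu^n_0,\rho_0)^\theta+\omega(\rho).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:G}, the definition of $\tau$ and H\"older's inequality, $\E\sup_{t\le t_0\wedge\tau}\dist(\nu^n_t,\nu^n_0)\le Ct_0^{1/3}$. Also $\dist(\rho_t,\rho_0)\le C\sqrt t$. Since $t_0^{\theta/3}=1/n$,
\begin{equation}\label{eq:layer}
\E\sup_{t\le t_0\wedge\tau}\dist(\nu^n_t,\rho_t)^\theta\le C\mathcal E .
\end{equation}

On $\{\tau>t_0\}$, both $\mu$ and $\rho$ are admissible on $[t_0,T']$. Write $u=t-t_0$, so that $\ell_t\le\lambda\sqrt u+\ell_0$. By \eqref{eq:g2},
\[
\omega_t(\mu)\le C\lambda u^{-1/2}+C\ell_0^\theta u^{-(1+\theta)/2},
\]
and hence $\omega(\mu)\le Cn^{-1/2}$. Put $\tau'=\tau$ on $\{\tau\le t_0\}$, and let
\[
Z=\sup_{t\le\tau'}\norm{\nu^n_t-\rho_t}_{-m}+\one_{\{\tau>t_0\}}\sup_{t_0\le t\le T'}\norm{\mu_t-\rho_t}_{-m}.
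\]
Lemma~\ref{lem:stab}, Lemma~\ref{lem:flux} and \eqref{eq:layer} give $\E Z\le C\mathcal E$.

Suppose that $\tau'<T$ and $\tau=\tau_r\wedge T$. Then either $N_r(\nu^n_{\tau'})\ge3\eps_*$, or $\tau>t_0$ and $N_r(\mu_{T'})=4\eps_*$. In both cases $Z\ge1/C$ by \eqref{eq:uc}. Markov's inequality and \eqref{eq:tau} give $\bP(\tau'<T)\le C\mathcal E$. The claim follows because $\cP(\R^d)$ is bounded in $H^{-m}$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:main}}
\emph{Part (i).} By Lemma~\ref{lem:apriori}, $\nu$ is admissible, and its defect is zero. Condition on $\cF_0$ and apply Proposition~\ref{prop:det} with $\rho=\nu$.

\smallskip
\emph{Part (ii).} By (F4), $\nu$ is the flow of marginals of a diffusion with drift $b_t=\Gamma*\nu_t$. Disintegrate this diffusion with respect to its starting point, and let $\rho^i$ be the flow of marginals from the point $x^i_0$. This is defined almost surely, since $\mathrm{Law}(x^i_0)\le n\nu_0$. The random flows $\rho^i$ are independent. Their average $\rho$ has drift $b$ and satisfies $\rho_0=\nu^n_0$ and $\E\rho_t=\nu_t$. By independence,
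\[
\E\norm{\rho_0-\nu_0}^2_{-m}\le\frac Cn,\qquad\E\norm{b_t(\rho_t-\nu_t)}^2_{-m_0}\le\frac{Ca_t^2}n .
\]
The mild equations and \eqref{eq:duh} give $\E\sup_t\norm{\rho_t-\nu_t}_{-m}\le C/\sqrt n$. By \eqref{eq:uc}, outside an event of probability $C/\sqrt n$ we have $\sup_tN_r(\rho_t)\le2\eps_*$, and then $\rho$ is admissible.

The fields $\xi^j_t=\Gamma*(\rho^j_t-\E\rho^j_t)$ are independent and centred. They are bounded by $Ct^{-1/2}$, by \eqref{eq:g2}. Separating the term $j=i$, we get
\[
\E\,\omega_t(\rho)^2\le\frac1n\sum_i\E\Big\la\rho^i_t,\Big|\frac1n\sum_j\xi^j_t\Big|^2\Big\ra\le\frac C{nt}.
\]
As $q<2$, this gives $\E\,\omega(\rho)\le C/\sqrt n$. Now apply Proposition~\ref{prop:det} conditionally on $\cF_0$.

\smallskip
\emph{Existence.} Here $n$ is fixed. Let $\chi:\R^{nd}\to[0,1]$ be continuous, equal to $1$ on configurations with $N_r\le3\eps_*$ and to $0$ on those with $N_r\ge4\eps_*$. Let $\mathbf b$ be $\chi$ times the drift of \eqref{eq:ps}, and define $\mathbf b^\ell$ in the same way from $\Gamma^\ell$. The diffusion $x^{(\ell)}$ with the bounded drift $\mathbf b^\ell$ satisfies \eqref{eq:ito}. So \eqref{eq:G} bounds $\E\int_0^TG\dd t$ uniformly in $\ell$. We also have
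\[
|\mathbf b^\ell|^p+|\mathbf b|^p\le Cn(1+G),\qquad|\mathbf b^\ell-\mathbf b|\le n\ell^{p-1}G .
\]
Hence $(x^{(\ell)},B)$ is tight. Let $(x,B)$ be a limit point as $\ell\to0$. Then $B$ is a Brownian motion in the filtration of $(x,B)$, and $\E\int_0^TG\dd t<\infty$ for $x$ by Fatou's lemma.

By Lemma~\ref{lem:speed} and Girsanov's theorem, for every open $O\subset\R^{nd}$ and every $\Lambda$,
\[
\E\int_0^T\one_O(x^{(\ell)}_t)\dd t\le\frac{C_n}\Lambda+\int_0^T1\wedge\big(e^{2\Lambda^2T}t^{-nd/4}\mathrm{Leb}(O)^{1/2}\big)\dd t .
\]
The same bound holds for $x$. The occupation measures are thus uniformly absolutely continuous. By truncation and Lusin's theorem, there are bounded continuous $g$ for which $\E\int_0^T|\mathbf b-g|\dd t$ is arbitrarily small, along $x$ and all $x^{(\ell)}$ at once. We can therefore pass to the limit and obtain $x_t=x_0+\int_0^t\mathbf b(x_s)\dd s+B_t$. Since $\chi=1$ before $\tau_r$, this is an $r$-solution. \qed

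\appendix

\section{Heat kernel bounds and the limit equation}\label{A:pde}

A \emph{flow with drift $b$} is the flow of marginals of a weak solution of $\mathrm dx_t=b_t(x_t)\dd t+\mathrm dB_t$. By It\^o's formula it satisfies $\rho_t=S_{t-s}\rho_s-\int_s^t\dv S_{t-u}(b_u\rho_u)\dd u$. By (F4), a weak-mild solution $\nu$ is a flow with drift $\Gamma*\nu_t$.

\begin{lemma}\label{lem:gauss}
Let $\rho$ be a flow with $|b_u|\le\Lambda(u-s)^{-1/2}$ on $(s,t]\subset[0,T]$, and put $\sigma=t-s$. Then $\rho_t\le c_\Lambda S_{c_\Lambda\sigma}\rho_s$, where $c_\Lambda$ depends only on $d$ and $\Lambda$. If $\Lambda\le1$, then
\begin{equation}\label{eq:g1}
U_\ell(\rho_t)\le c\,U_{\ell\vee\sqrt\sigma}(\rho_s),\qquad\ell\ge0 .
\end{equation}
If $\Lambda\le C$, then
\begin{equation}\label{eq:g2}
\norm{k_0^p*\rho_t}_\infty\le C\sigma^{-p/2},\qquad\norm{(k_0-k_\ell)*\rho_t}_\infty\le C\sigma^{-1/2}\min\{1,\ell/\sqrt\sigma\}.
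\end{equation}
\end{lemma}

\begin{proof}
By scaling take $s=0$ and $t=1$. The drift is bounded on $[1/2,1]$, and $|x_{1/2}-x_0-B_{1/2}|\le2\Lambda$. So (F2) gives $\rho_1(y)\le c_\Lambda\E\exp(-|y-x_0-B_{1/2}|^2/c_\Lambda)$, which implies the first claim. Estimate \eqref{eq:g1} follows from $S_{c\sigma}k_0\le c\,k_{\sqrt\sigma}$ and $U_\ell(S_{c\sigma}\rho_s)\le U_\ell(\rho_s)$. For \eqref{eq:g2} we may assume $\kappa>0$, so that $p<2\le d$. Use $\rho_t\le C\sigma^{-d/2}$ on $\{|z|\le\sqrt\sigma\}$, and the total mass on the complement.
\end{proof}

\begin{definition}\label{def:adm}
A flow $\rho$ with drift $b$ is admissible on $[s,s']\subset[0,T]$ if $|b_t|\le a_{t-s}$ and $N_r(\rho_t)\le\eps^2$ there. Its defect $\omega(\rho)$ is the $L^q(s,s')$ norm of $\omega_t(\rho)=\la\rho_t,|b_t-\Gamma*\rho_t|\ra$.
\end{definition}

\begin{lemma}\label{lem:apriori}
An admissible flow on $[s,s']$ satisfies $U_0(\rho_t)\le a_{t-s}$. A weak-mild solution on $[s,s']$ with $N_r\le\eps^2$ is admissible. This remains true for time-dependent kernels satisfying \eqref{H}.
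\end{lemma}

\begin{proof}
Take $s=0$. Suppose that $N_r(\rho_t)\le\eps^2$ and $|b_t|\le\Lambda(t\wedge r^2)^{-1/2}$ for all $t$, with $\Lambda\ge1$. Put $\sigma=(t\wedge r^2)/(2\Lambda^2)$. Then $|b|\le\sigma^{-1/2}$ on $[t-\sigma,t]$. For small $\eps$, \eqref{eq:g1} gives
\[
U_0(\rho_t)\le c\,U_{\sqrt\sigma}(\rho_{t-\sigma})\le\frac{c\eps^2}{\sqrt\sigma}\le\frac{\eps\Lambda}{\sqrt{t\wedge r^2}} .
\]
The choice $\Lambda=1$ proves the first claim. For a weak-mild solution take $\Lambda=\max\{1,\sup_t\sqrt{t\wedge r^2}\,U_0(\rho_t)\}$, which is finite. The display gives $\Lambda\le\max\{1,\eps\Lambda\}$. So $\Lambda=1$ and $|b_t|\le U_0(\rho_t)\le a_t$.
\end{proof}

By \eqref{eq:g2}, the solutions given by (F3) are weak-mild solutions, so the lemma applies to them.

\begin{lemma}\label{lem:stab}
Let $\rho,\rho'$ be admissible on $[s,s']$, with drifts $b,b'$, and let $j_t=\norm{b_t\rho_t-b'_t\rho'_t}_\TV$. Then
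\[
\sup_{s\le t\le s'}\norm{\rho_t-\rho'_t}_{-m}+\norm j_{L^q(s,s')}\le C\big(\dist(\rho_s,\rho'_s)^\theta+\omega(\rho)+\omega(\rho')\big).
\]
\end{lemma}

\begin{proof}
Take $s=0$. By Lemma~\ref{lem:apriori} and Fubini's theorem,
\[
j_t\le\omega_t(\rho)+\omega_t(\rho')+2a_t\norm{\rho_t-\rho'_t}_\TV .
\]
Since $\norm{S_t\delta_x-S_t\delta_y}_\TV\le c\min\{1,|x-y|/\sqrt t\}$, the mild equations give
\begin{equation}\label{eq:tv}
\norm{\rho_t-\rho'_t}_\TV\le Ct^{-\theta/2}\dist(\rho_0,\rho_0')^\theta+c\int_0^t\frac{j_u\dd u}{\sqrt{t-u}} .
\end{equation}
Let $g_t=\omega_t(\rho)+\omega_t(\rho')+Ct^{-(1+\theta)/2}\dist(\rho_0,\rho'_0)^\theta$ and $\tilde j_t=e^{-\gamma t}j_t$. Using $a_t\le\eps t^{-1/2}+1/r$, we get
\[
\tilde j_t\le g_t+c\eps\int_0^1\frac{\tilde j_{tu}\dd u}{\sqrt{1-u}}+\frac cr\int_0^t\frac{e^{-\gamma(t-u)}}{\sqrt{t-u}}\tilde j_u\dd u .
\]
By the inequalities of Minkowski and Young, and because $q>1$, the last two terms have $L^q$ norm at most $c(\eps+r^{-1}\gamma^{-1/2})\norm{\tilde j}_{L^q}$. This norm is finite, since $j_t\le2a_t$. Taking $\eps$ small and $\gamma$ large gives $\norm j_{L^q}\le C\norm g_{L^q}$. Finally $t^{-(1+\theta)/2}\in L^q$, and \eqref{eq:duh} gives the bound in $H^{-m}$.
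\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wp}]
Let $\nu$ be a weak-mild solution on $[0,T]$. By \eqref{eq:atom} and continuity, there is $t_1>0$ such that $N_r(\nu_t)\le\eps_*$ for $t\le t_1$ and all small $r$. On $[t_1,T]$ we have $N_r(\nu_t)\le rU_0(\nu_t)$, and $U_0(\nu_t)$ is bounded. This proves \eqref{eq:nc}. Uniqueness follows from Lemmas~\ref{lem:apriori} and~\ref{lem:stab}.

For existence, suppose $N_r(\nu_0)\le\eps_*$, and let $\nu^{(\ell)}$ solve the equation with kernel $\Gamma^\ell$. It is admissible as long as $N_r(\nu^{(\ell)}_t)\le\eps^2$. During that time, and for $t\le r^2$, the underlying diffusion satisfies $|x_t-x_0-B_t|\le2\sqrt t$. By \eqref{eq:uc}, $\nu^{(\ell)}$ is therefore admissible up to a time $T_1>0$ that depends neither on $\ell$ nor on $\nu_0$. The same bound shows that its marginals are tight.

By \eqref{eq:g2}, $\omega(\nu^{(\ell)})\le C\ell^\theta$. By Lemma~\ref{lem:stab} and \eqref{eq:tv}, $\nu^{(\ell)}$ converges as $\ell\to0$ to a flow of probability measures $\nu$, both in $C([0,T_1],H^{-m})$ and in $L^1(0,T_1;\TV)$. Lower semicontinuity gives $U_0(\nu_t)\le a_t$. The fluxes converge in $L^q(0,T_1;\TV)$, and their limit is $(\Gamma*\nu_t)\nu_t$ by the first display in the proof of Lemma~\ref{lem:stab}. So $\nu$ is a weak-mild solution.

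A solution can thus be extended by $T_1$ from any time at which $N_r\le\eps_*$. By \eqref{eq:g1}, $U_0$ stays bounded across the junction. This gives the maximal solution and the last assertion.
\end{proof}

\section{A self-normalized decoupling inequality}\label{A:dec}

Let $n\ge2$, and let $Y=(Y^1,\dots,Y^n)$ be a random configuration with empirical measure $\nu$. Let $\mu^1,\dots,\mu^n\in\cP(\R^d)$ have average $\mu$, and put $\eta=\nu-\mu$. Let $H\ge1+\mathrm{Ent}(\mathrm{Law}(Y)\,|\,Q)$, where $Q=\bigotimes_i\mu^i$. In the next lemma the coefficient of $H$ involves only the first moment of the kernel. This is what keeps the Gronwall factor in Lemma~\ref{lem:ent} small.

\begin{lemma}\label{lem:dec}
Let $\ell>0$ and $a\ge U_\ell(\mu)$ satisfy $\norm{k_\ell}_\infty\le na/(4\log n)$. Let $E$ be an event on which $U_\ell(\nu)\le a$, and set
\[
V=\max_i\norm{k_\ell^2*\mu^i}_\infty+\E\Big[\frac{\one_E}{n^2}\sum_{i\ne j}k_\ell(Y^i-Y^j)^2\Big].
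\]
Then, for every separable Hilbert space $\cH$ and every bounded Borel $f:\R^d\to\cH^d$,
\begin{align}
\E\Big[\one_E\sum_i|(\Gamma^\ell*\eta)(Y^i)|^2\Big]&\le c\,(a^2H+V),\label{eq:dec1}\\
\E\big[\one_E\norm{\la\eta,f\cdot(\Gamma^\ell*\eta)\ra}_\cH\big]&\le\frac cn\norm f_\infty\sqrt{H(a^2H+V)}.\label{eq:dec2}
\end{align}
\end{lemma}

\begin{proof}
Let $\bar Y$ have law $Q$ and be independent of $(Y,E)$. Put $\eta^i=\delta_{Y^i}-\mu^i$ and $\bar\eta^i=\delta_{Y^i}-\delta_{\bar Y^i}$.

\emph{Step 1: random signs.} Let $J\subset\{1,\dots,n\}$. Let $g$ be a bounded Hilbert-valued function, which may depend on $(Y^i,\bar Y^i)_{i\notin J}$. Let $\mathsf A$ be the operator on $\R^J$ with columns $\la\bar\eta^j,g\ra$. We claim that
\begin{equation}\label{eq:sn}
\Big\lVert\sum_{j\in J}\la\bar\eta^j,g\ra\Big\rVert^2\le2\norm{\mathsf A}_{\rm HS}^2+\norm{\mathsf A}_{\rm op}^2\,\Xi,\qquad\Xi\ge0,\quad\E\,\Xi\le4H .
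\end{equation}
Let $\Xi$ be the smallest nonnegative number for which the first inequality holds. Under $Q\otimes Q$, exchanging $Y^j$ and $\bar Y^j$ for $j\in J$ preserves the law. It changes the sign of one column and preserves both norms of $\mathsf A$. Let $\varsigma$ be a vector of independent uniform signs, $s_l$ the singular values of $\mathsf A$, and $\gamma=1/(4\norm{\mathsf A}_{\rm op}^2)$. Gaussian linearization and $\cosh x\le e^{x^2/2}$ give
\[
\E_\varsigma e^{\gamma\norm{\mathsf A\varsigma}^2}\le\prod_l(1-2\gamma s_l^2)^{-1/2}\le e^{2\gamma\norm{\mathsf A}^2_{\rm HS}} .
\]
Hence $\E_{Q\otimes Q}e^{\Xi/4}\le2$, and the entropy inequality gives \eqref{eq:sn}.

\emph{Step 2: a fixed partition.} Let $I,J$ partition $\{1,\dots,n\}$, and set
\[
Z=\frac1n\sum_{j\in J}\Gamma^\ell*\bar\eta^j,\qquad\Sigma=\sum_{i\in I}\big(|Z(Y^i)|^2+|Z(\bar Y^i)|^2\big).
\]
Let $\bar E$ be the event that $\frac1n\sum_{j\ne l}k_\ell(x-\bar Y^j)\le3a$ for all $l$ and all $x\in\{Y^l,\bar Y^l\}$. Given $x$, this sum has mean at most $a$, and its terms are independent and at most $a/(4\log n)$. Chernoff's bound gives $\bP(\bar E^c)\le2n\cdot n^{-4}$. Since $\Sigma\le8n\norm{k_\ell}_\infty^2$, we get $\E[\one_{\bar E^c}\Sigma]\le ca^2$.

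Apply \eqref{eq:sn} to $g(y)=\frac1n(\Gamma^\ell(x,y))_x$, where $x$ runs through $Y^i$ and $\bar Y^i$ for $i\in I$. The left side is $\Sigma$, and $\E[\one_E\norm{\mathsf A}^2_{\rm HS}]\le cV$. The entries of $\mathsf A$ have norm at most $\frac1n(k_\ell(x-Y^j)+k_\ell(x-\bar Y^j))$. On $E\cap\bar E$, these numbers have row sums at most $4a$ and column sums at most $8a$. Schur's test gives $\norm{\mathsf A}_{\rm op}^2\le32a^2$ there. Thus
\begin{equation}\label{eq:Sigma}
\E[\one_E\Sigma]\le c\,(a^2H+V).
\end{equation}
Now apply \eqref{eq:sn} with $I$ in place of $J$ and $g=\frac1nf\cdot Z$. Here $\norm{\mathsf A}_{\rm op}^2\le\norm{\mathsf A}^2_{\rm HS}\le2\norm f_\infty^2\Sigma/n^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:bil}
\E\Big[\one_E\Big\lVert\frac1n\sum_{i\in I}\la\bar\eta^i,f\cdot Z\ra\Big\rVert_\cH\Big]\le\frac cn\norm f_\infty\sqrt{H\,\E[\one_E\Sigma]}.
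\end{equation}

\emph{Step 3: averaging.} Choose $I$ uniformly among all subsets, independently of the rest, and let $\E'$ integrate over $(I,\bar Y)$ only. Then
\begin{align*}
\frac1n\sum_{j\ne i}(\Gamma^\ell*\eta^j)(Y^i)&=4\,\E'\big[\one_{\{i\in I\}}Z(Y^i)\big],\\
\frac1{n^2}\sum_{i\ne j}\la\eta^i,f\cdot(\Gamma^\ell*\eta^j)\ra&=4\,\E'\Big[\frac1n\sum_{i\in I}\la\bar\eta^i,f\cdot Z\ra\Big].
\end{align*}
By Jensen's inequality, \eqref{eq:Sigma} and \eqref{eq:bil} bound the off-diagonal parts of \eqref{eq:dec1} and \eqref{eq:dec2}. For the diagonal parts, use $|\Gamma^\ell(x,x)|\le K\le\sqrt V$ and $\norm{k_\ell*\mu^i}_\infty\le\sqrt V$. These give $|(\Gamma^\ell*\eta^i)(Y^i)|\le2\sqrt V$ and $\norm{\la\eta^i,f\cdot(\Gamma^\ell*\eta^i)\ra}_\cH\le4\norm f_\infty\sqrt V$, which suffices.
\end{proof}

\end{document}
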